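\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{corollary}[lem]{Corollary}
\newtheorem{conjecture}{Conjecture}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\mindeg}{\mathrm{mindeg}}
\newcommand{\minclass}{\mathrm{minclass}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{A spectral form of the Product Decomposition Conjecture for simple groups of Lie type}
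\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a subset of size at least two in a finite simple group $G$ of Lie type of rank $r$. We prove that, once $k\geq Cr$, a product of $k$ random conjugates of $S$ has operator norm at most $\min\{\dim\rho,|S|^k\}^{-c}$ in every nontrivial irreducible representation $\rho$. Boundedly many conjugates suffice when the quotients of elements of $S$ have large conjugacy classes. The constants depend on neither the rank nor the field.

It follows that the $O(\log|G|/\log|S|)$ factors in the Product Decomposition Conjecture can be drawn from only $O(r)$ distinct conjugates, and that a single choice of conjugates expands all subsets of $G$ at once.
\end{abstract}

\maketitle

\section{Introduction}

We start from two theorems about products of conjugates. The first was proved by Gill, Pyber and Szab\'o \cite{GPS}, following work of Rodgers and Saxl \cite{RS} and of Gill, Pyber, Short and Szab\'o \cite{GPSS}.

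\begin{theorem}\label{t: gps}
For each $r$ there is a constant $C(r)$ with the following property. If $G$ is a finite simple group of Lie type of rank $r$, and the subsets $S_1,\dots,S_k$ satisfy $\prod|S_i|\geq|G|^{C(r)}$, then $G$ is a product $S_1^{g_1}\cdots S_k^{g_k}$.
\end{theorem}

The dependence on the rank has since been removed, by Mar\'oti and Pyber \cite{MP} for normal subsets, and by Gill, Lifshitz, Pyber and Szab\'o \cite{GLPS} together with Lifshitz \cite{Lif} for arbitrary ones. The last two papers settle the Product Decomposition Conjecture of Liebeck, Nikolov and Shalev \cite{LNS}:

\begin{theorem}\label{t: lns}
If $S$ is a subset of size at least two in a non-abelian finite simple group $G$, then $G$ is a product of $O(\log|G|/\log|S|)$ conjugates of $S$.
\end{theorem}

In the proofs of these theorems, every new factor is conjugated by a new element, chosen to suit the product built so far. We show that a short product of conjugates is already an expander, with a spectral bound of the best possible shape.

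For a probability measure $\mu$ on $G$ and a unitary representation $\rho$ of degree $d_\rho$, put $\rho(\mu)=\sum_x\mu(x)\rho(x)$. A subset stands for its uniform measure, $\|\cdot\|$ is the operator norm, and random elements are uniform and independent unless we say otherwise. \emph{Almost surely} means with probability tending to $1$ as $|G|\to\infty$, uniformly in all other data.

\begin{theorem}\label{t: main}
There are absolute constants $C,c>0$ for which the following holds. Let $G$ be a finite simple group of Lie type of rank $r$, let $S_1,\dots,S_k$ be subsets of size at least $s\geq2$, and suppose that $k\geq C\min\{r,\log|G|/\log s\}$. If $g_1,\dots,g_k$ are random then, almost surely, every nontrivial irreducible $\rho$ satisfies
\[
\|\rho(S_1^{g_1})\cdots\rho(S_k^{g_k})\|\leq\min\{d_\rho,s^k\}^{-c}.
\]
\end{theorem}

The rank enters only because the sets may consist of elements such as transvections. Call a probability measure $\mu$ \emph{$(M,m)$-spread} if two independent samples $x,y$ of $\mu$ satisfy $|(x^{-1}y)^G|<M$ with probability at most $1/m$. Theorem~\ref{t: main} is a special case of the next statement, whose hypothesis is modelled on that of Rodgers and Saxl.

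\begin{theorem}\label{t: spread}
There are absolute constants $C,c>0$ for which the following holds. Let $G$ be a finite simple group of Lie type, and let $\mu_1,\dots,\mu_k$ be $(M,m)$-spread, where $m\geq4/3$ and $M^k\geq|G|^C$. If $g_1,\dots,g_k$ are random then, almost surely, every nontrivial irreducible $\rho$ satisfies
\[
\|\rho(\mu_1^{g_1})\cdots\rho(\mu_k^{g_k})\|\leq\min\{d_\rho,m^k\}^{-c}.
\]
\end{theorem}

For instance, if the quotient of any two distinct elements of $S$ has at least $|G|^{\delta}$ conjugates, then $O(1/\delta)$ random conjugates of $S$ give the bound $\min\{d_\rho,|S|\}^{-c}$, however small $S$ is.

Three comments place these results. First, the methods of \cite{GLPS,Lif} estimate Hilbert--Schmidt norms. They control the operator norm in all representations only when $s^k$ is a large power of $|G|$. Our theorems are new in the complementary range, where the product set may be far smaller than $G$.

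Second, both the number of factors and the bound have the right order. Fewer than $n$ transvections of $\SL_n(q)$ fix a nonzero vector. Moreover, if each $|S_i|=s$, then by Plancherel's formula the square of the norm is at least $s^{-k}-|G|^{-1}$ for some nontrivial $\rho$.

Third, the theorems yield statements about sets that do not follow from Theorem~\ref{t: lns}.

\begin{corollary}\label{c: few}
There is an absolute constant $C$ such that, if $G$ is a finite simple group of Lie type of rank $r$ and $S\subseteq G$ has at least two elements, then
\[
G=(S^{g_1}\cdots S^{g_k})^t\qquad\text{with}\qquad k\leq Cr,\quad kt\leq C\log|G|/\log|S|.
\]
\end{corollary}

\begin{corollary}\label{c: growth}
There is an absolute constant $c>0$ such that, under the hypotheses of Theorem~\ref{t: main}, the set $A=S_1^{g_1}\cdots S_k^{g_k}$ almost surely satisfies
\[
|AB|\geq\tfrac13|B|\min\{|G|/|B|,s^k\}^{c}\qquad\text{for every nonempty }B\subseteq G.
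\]
\end{corollary}

In the skew product theorems of \cite{GLPS,Lif} the conjugating element depends on $B$. Here it does not.

\begin{corollary}\label{c: classes}
There are absolute constants $C,c>0$ for which the following holds. Let $\cC_1,\dots,\cC_k$ be conjugacy classes of a finite simple group $G$ of Lie type with $\prod|\cC_i|\geq|G|^C$, and choose $x_i\in\cC_i$ at random. Almost surely, $\sum_i\|\rho(x_i)v-v\|^2\geq c$ for every nontrivial irreducible $\rho$ and every unit vector $v$.
\end{corollary}

Corollary~\ref{c: classes} may be compared with the expansion theorems of Bourgain and Gamburd \cite{BG}, of Breuillard, Green, Guralnick and Tao \cite{BGGT} and of Becker and Breuillard \cite{BB}. These apply to pairs of elements, but their constants depend on the rank. The expanders of Kassabov, Lubotzky and Nikolov \cite{KLN} are uniform in the rank, but use specially constructed generators.

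We have not computed the constants, and we prove nothing about alternating groups. For those we expect the following.

\begin{conjecture}
For every $\delta>0$ there are $k$ and $c>0$ as follows. If $S\subseteq\mathrm{Alt}(n)$ and the quotient of any two distinct elements of $S$ fixes at most $n^{1-\delta}$ points, then a product of $k$ random conjugates of $S$ almost surely has norm at most $\min\{d_\rho,|S|\}^{-c}$ in every nontrivial irreducible $\rho$.
\end{conjecture}

\subsection{Structure of the paper}
The results that we quote are collected in \S\ref{s: background}. As in \cite{GPS}, the argument is divided according to the size of the sets. Medium-sized sets are treated in \S\ref{s: medium}, large sets in \S\ref{s: large}, and small sets in \S\ref{s: small}. The theorems and their corollaries are deduced in \S\ref{s: proof}.

The main difficulty is to analyse words in which the same random element occurs many times. The new tool is Lemma~\ref{l: decoupling}, which compares such a word with its value at a low-rank perturbation of that element. It is applied in Proposition~\ref{p: perturb}.

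\subsection{Sources of the method}
Averaging over a random conjugate is used in \cite{GPS}. Combining this with Schur orthogonality and character bounds, as we do in Lemma~\ref{l: finish}, is due to \cite{GLPS,Lif}. Lemma~\ref{l: trajectory} adapts to words with constants the trajectory method of Broder and Shamir \cite{BS}, which Eberhard and Jezernik \cite{EJ} developed for classical groups. The leading-term argument in \S\ref{s: small} is familiar from the study of generalized identities \cite{Tom}.

\section{Necessary background}\label{s: background}

Throughout, $G$ is a finite simple group of Lie type of rank $r$ over $\Fq$, and $|G|$ is assumed to be sufficiently large. Put
\[
L=\log q+\sqrt r .
\]
The letter $c$ denotes a positive constant that may change from line to line. It may depend on the parameters called $\eps$ and $\alpha$, but never on $G$. An event holds \emph{with high probability} if it fails with probability at most $e^{-cL}$.

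The next result is \cite[Theorem~A]{LT}.

\begin{prop}\label{p: LT}
There is an absolute constant $0<c_0\leq1$ such that $|\chi(x)|\leq\chi(1)^{1-c_0\log|x^G|/\log|G|}$ for all $x\in G$ and all irreducible characters $\chi$.
\end{prop}

Let $\mindeg(G)$ be the least degree of a nontrivial irreducible representation, and $\minclass(G)$ the least size of a nontrivial class.

\begin{prop}\label{p: facts}
There is an absolute constant $C_0\geq1$ such that:
\begin{enumerate}
\item $\mindeg(G)\geq q^{r/C_0}$, and so $\mindeg(G)\geq e^{cL}$;
\item $|G|\leq\minclass(G)^{C_0r}$;
\item for $M\geq1$, at most $M^{C_0}$ elements $x$ satisfy $|x^G|<M$;
\item $\sum_{\rho\neq1}d_\rho^{-2}\to0$ as $|G|\to\infty$, where $\rho$ runs over the nontrivial irreducibles.
\end{enumerate}
\end{prop}

For (1) see \cite{LaS}, for (2) see \cite[\S2]{GPS}, and for (4) see \cite{LS05}. Part (3) holds because the number of classes is at most $q^{O(r)}$ \cite{LP}, which is bounded by a fixed power of $\minclass(G)$.

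In bounded rank we shall need the Schwartz--Zippel estimate \cite[Proposition~5.4]{BGGT}. Write $G=\widetilde G/Z(\widetilde G)$, where $\widetilde G$ lies in a connected simple algebraic group $\mathbf G$ of matrices of size $O_r(1)$.

\begin{prop}\label{p: SZ}
A polynomial of degree $D$ in the matrix entries that is not identically zero on $\mathbf G$ vanishes on a proportion $O_r(Dq^{-c})$ of $\widetilde G$.
\end{prop}

We regard measures as elements of the group algebra, and write $a^*(x)=a(x^{-1})$. For an even integer $u\geq2$ and for $\eps>0$, put
\[
a^{[u]}=(a^*a)^{u/2},\qquad \Sigma_\eps=\{x\in G:|x^G|<|G|^\eps\}.
\]
The set $\Sigma_\eps$ is normal and symmetric, and $\Sigma_\eps\Sigma_\eps\subseteq\Sigma_{2\eps}$.

\begin{lem}\label{l: translates}
Let $a$ be a probability measure with $a^{[u]}(\Sigma_\eps)\leq\eta^2$. Then $a^{[u]}$ and $(a^*)^{[u]}$ give mass at most $\eta$ to every translate of $\Sigma_{\eps/2}$.
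\end{lem}
\begin{proof}
Write $a^{[u]}=\nu^*\nu$, where $\nu$ is the product of the last $u/2$ factors. Then $\nu(x\Sigma_{\eps/2})^2\leq a^{[u]}(\Sigma_\eps)$ for all $x$. The bound passes to any product of probability measures having $\nu$ as a factor, and both measures in the statement are of this kind.
\end{proof}

The trace $\tr$ is always normalized so that $\tr 1=1$, and $\|X\|_p=(\tr|X|^p)^{1/p}$. For a unitary representation $\pi$ we write $\|a\|_{p,\pi}=\|\pi(a)\|_p$. If $p$ is even, then
\begin{equation}\label{e: moment}
\|a\|_{p,\pi}^p=\sum_xa^{[p]}(x)\tr\pi(x).
\end{equation}
We use the Araki--Lieb--Thirring inequality \cite{Ara}.

\begin{prop}\label{p: ALT}
If $X,Y$ are positive semidefinite matrices and $u,p\geq1$, then $\|XY\|_{up}^{up}\leq\|X^uY^u\|_p^p$.
\end{prop}

Together with polar decomposition this gives, for $g\in G$ and even $u$,
\begin{equation}\label{e: ALT}
\|agb\|_{up,\pi}^{up}\leq\|a^{[u]}\,g\,(b^*)^{[u]}\|_{p,\pi}^p .
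\end{equation}

The following count will be used twice.

\begin{lem}\label{l: words}
Let $a=\frac1N\sum_{i=1}^Nx_i$, where $x_i=b_igb_i'$ with $b_i,b_i',g\in G$, and let $p$ be even. Then $a^{[p]}$ is the distribution of $x_{i_1}^{-1}x_{i_2}\cdots x_{i_{p-1}}^{-1}x_{i_p}$ for random indices. For all but a proportion $(4/N)^{p/2}$ of the sequences of indices, this product has the form
\begin{equation}\label{e: word}
w(g)=y_0\,g^{-1}y_1\,g\,y_2\,g^{-1}\cdots y_{l-1}\,g\,y_l,\qquad 2\leq l\leq p,
\end{equation}
where the $y_i$ do not involve $g$, and the \emph{inner constants} $y_1,\dots,y_{l-1}$ are alternately of the form $b_i^{-1}b_j$ and $b_i'(b_j')^{-1}$ with $i\neq j$.
\end{lem}
\begin{proof}
Reduce the word, treating the $x_i$ as free letters. The signs still alternate, so a nonempty reduced word has the stated form. If the word reduces to the empty word, then its indices agree along one of at most $2^p$ noncrossing pairings. There are at most $2^pN^{p/2}$ such sequences.
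\end{proof}

Finally, suppose that $G$ is classical. Then $G=\Gh/Z(\Gh)$, where $\Gh$ is one of $\SL(V)$, $\operatorname{SU}(V)$, $\operatorname{Sp}(V)$, $\Omega(V)$. Here $V$ has dimension $n$ over a field $F$ of order $Q\in\{q,q^2\}$, and odd-dimensional orthogonal groups in characteristic two are regarded as symplectic groups. We lift elements to $\Gh$ when convenient. The \emph{support} of $x$ is $\supp x=\min_\lambda\rank(x-\lambda)$, where $\lambda$ runs over the algebraic closure of $F$. It is subadditive. After increasing $C_0$, we have (see \cite{LS99,LT})
\begin{equation}\label{e: support}
\frac{\supp x}{C_0n}\leq\frac{\log|x^G|}{\log|G|}\leq\frac{C_0\supp x}{n}.
\end{equation}

Let $\pi_j$ be the permutation representation of $G$ on the one-dimensional subspaces of $V^j$. Put $\tau_j(x)=\tr\pi_j(x)$ and $\|a\|_{p,j}=\|a\|_{p,\pi_j}$. Counting eigenvectors gives
\begin{equation}\label{e: tau}
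\tau_j(x)\leq Q^{1-j\supp x},\qquad\text{and}\qquad\tau_j(x)\geq\tfrac12Q^{-j\supp x}\ \text{ if }\supp x<n/2 .
\end{equation}

\begin{lem}\label{l: convert}
Let $0<\alpha\leq1$, let $\eps=\alpha/(4C_0)$, and let $n$ be large in terms of $\alpha$. If a probability measure $\mu$ satisfies $\sum_x\mu(x)\tau_j(x)\leq Q^{-\alpha jn}$, then $\mu(\Sigma_\eps)\leq q^{-\eps jn}$.
\end{lem}
\begin{proof}
By \eqref{e: support} and \eqref{e: tau}, $\tau_j\geq\frac12Q^{-\alpha jn/4}$ on $\Sigma_\eps$. Hence $\mu(\Sigma_\eps)\leq2Q^{-3\alpha jn/4}$.
\end{proof}

\section{Medium-sized sets}\label{s: medium}

In this section $G$ is classical, and $n$ is large in terms of any fixed parameters.

\begin{lem}\label{l: orbit}
Let $U$ be a subspace of $V$ of dimension $i\leq n/4$, and let $v\in V\setminus U$. The orbit of $v$ under the pointwise stabilizer of $U$ in $\Gh$ has at least $Q^{n-i-2}$ elements. The same is true in $V^*$.
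\end{lem}
\begin{proof}
For $\SL(V)$ the orbit is $V\setminus U$, and similarly in $V^*$. In the other cases the form identifies $V^*$ with $V$, up to a field automorphism. The space $U^\perp$ contains a hyperbolic pair, so it is spanned by singular vectors. Choose a singular $x\in U^\perp$ with $(v,x)\neq0$. For each $y\in(U+\langle x\rangle)^\perp$, the Eichler transformation associated with $x$ and $y$ lies in $\Gh$, fixes $U$ pointwise, and maps $v$ into $v+(v,x)y+\langle x\rangle$. These images lie in at least $Q^{n-i-2}$ different cosets of $\langle x\rangle$.
\end{proof}

\begin{lem}\label{l: trajectory}
Fix $0<\alpha\leq1$. Let $w$ be a word of the form \eqref{e: word} with $l\leq\alpha n/10$, whose inner constants all have support at least $\alpha n$. Then $\E_g\,\tau_1(w(g))\leq Q^{-\alpha n/2}$.
\end{lem}
\begin{proof}
Fix a nonzero $v\in V$. Compute $w(g)v$ from right to left, revealing the values of $g$ and $g^{-1}$ as they are needed. At each stage $g$ is known on a subspace $D$, and $g^{-1}$ is known on $gD$, where $\dim D\leq l$. Call a step \emph{free} if its input lies outside the subspace on which the relevant map is known. The first step is free. By Lemma~\ref{l: orbit}, the output of a free step is uniform on a set of size at least $Q^{n-l-2}$.

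Suppose that a free step outputs $v'$. The next step applies the opposite map to $yv'$, where $y$ is an inner constant. That map is known on $R+\langle v'\rangle$, where $R$ was determined before $v'$ was revealed. So the next step is free unless $(y-\lambda)v'\in R$ for some $\lambda\in F$. At most $Q^{1+l+n-\alpha n}$ vectors $v'$ have this property, so it has probability at most $Q^{2l+3-\alpha n}$.

If the last step is free, then $w(g)v\in\langle v\rangle$ with probability at most $Q^{l+3-n}$. Altogether, $w(g)$ fixes $\langle v\rangle$ with probability at most $lQ^{2l+3-\alpha n}\leq Q^{-\alpha n/2}$.
\end{proof}

The first of the two main steps of this section improves a saving of $e^{-\eps H}$ to a saving of $q^{-\eps'n}$. The length of the word grows only in proportion.

\begin{prop}\label{p: first}
For each $\eps>0$ there is an $\eps'>0$ as follows. Let $L\leq H\leq n\log q$ and let $u$ be even. There is an even $u'\leq4un\log q/H$ such that, whenever the probability measures $a,b$ satisfy $a^{[u]}(\Sigma_\eps),\,b^{[u]}(\Sigma_\eps)\leq e^{-\eps H}$, a random $g$ satisfies
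\[
(agb)^{[u']}(\Sigma_{\eps'})\leq q^{-\eps'n}
\]
with high probability.
\end{prop}
\begin{proof}
We may assume that $\eps\leq1$. Put $A=a^{[u]}$, $B=(b^*)^{[u]}$, $\eta=e^{-\eps H/2}$ and $N=\lfloor\eta^{-1/4}\rfloor$. Put also
\[
\alpha=\frac{\eps}{2C_0},\qquad p=2\left\lceil\frac{\alpha n\log q}{40H}\right\rceil .
\]
Since $\log q\leq H\leq n\log q$, we have $p\leq\alpha n/10$ and $p\leq4n\log q/H$.

Take independent samples $b_1,\dots,b_N$ of $A$ and $b_1',\dots,b_N'$ of $B$, and let $Z=\frac1N\sum b_igb_i'$. The average of $Z$ over the samples is $AgB$. Call the sample \emph{good} if $b_i^{-1}b_j$ and $b_i'(b_j')^{-1}$ lie outside $\Sigma_{\eps/2}$ whenever $i\neq j$. By \eqref{e: support}, these elements then have support at least $\alpha n$. By Lemma~\ref{l: translates}, the sample fails to be good with probability at most $2N^2\eta\leq2\eta^{1/2}$.

For a good sample, \eqref{e: moment} and Lemmas~\ref{l: words} and~\ref{l: trajectory} give $\E_g\|Z\|_{p,1}^p\leq(4/N)^{p/2}+Q^{-\alpha n/2}$. The triangle inequality and Jensen's inequality now yield
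\[
\E_g\|AgB\|_{p,1}\leq2\eta^{1/2}+2N^{-1/2}+Q^{-\alpha n/(2p)}\leq e^{-cH}.
\]
By Markov's inequality, with high probability $\|AgB\|_{p,1}^p\leq e^{-cHp/2}$, and this is at most $Q^{-\alpha'n}$ for some $\alpha'>0$ depending only on $\eps$. By \eqref{e: ALT} the same bound holds for $\|agb\|_{up,1}^{up}$. Take $u'=up$, and apply \eqref{e: moment} and Lemma~\ref{l: convert}.
\end{proof}

This argument cannot reach the larger representations. Following $j$ vectors through a word of length $l$ reveals $jl$ values of $g$, and only $n$ are available. The next lemma gets round this obstacle: it allows us to fix $g$ and to use the randomness of the constants instead.

\begin{lem}\label{l: decoupling}
Let $\pi$ be a real orthogonal representation of $G$, let $A,B$ be probability measures, and let $p>1$. Suppose that the $G$-valued variables $g,g'$ are independent and identically distributed conditionally on a variable $g_0$. Put
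\[
T_{g,g'}=\sum_{x,y}A(x)B(y)\,\pi(xgy)\otimes\pi(xg'y).
\]
Then $\bigl(\E\|AgB\|_{p,\pi}\bigr)^2\leq\E\|T_{g,g'}\|_p$.
\end{lem}
\begin{proof}
Let $p'$ be the exponent dual to $p$. For each $g$ choose a real matrix $D_g$ with $\|D_g\|_{p'}\leq1$ and $\tr(\pi(AgB)D_g)=\|AgB\|_{p,\pi}$. Let $\omega=(x,y)$ have law $A\times B$, independently of everything else, and put $\phi(\omega,g)=\tr(\pi(xgy)D_g)$. By H\"older's inequality,
\[
\E_\omega\,\phi(\omega,g)\phi(\omega,g')=\tr\bigl(T_{g,g'}(D_g\otimes D_{g'})\bigr)\leq\|T_{g,g'}\|_p .
\]
On the other hand, conditional independence gives
\[
\E\,\phi(\omega,g)\phi(\omega,g')=\E\Bigl(\E[\phi(\omega,g)\mid\omega,g_0]^2\Bigr)\geq\bigl(\E\,\phi(\omega,g)\bigr)^2=\bigl(\E\|AgB\|_{p,\pi}\bigr)^2.\qedhere
\]
\end{proof}

Call a probability measure a \emph{$t$-design} if, for any two $t$-dimensional subspaces $E,E'$ of $V$ or of $V^*$, it gives the set $\{x:xE=E'\}$ at most twice its uniform measure. The product of a $t$-design with any probability measure, on either side, is a $t$-design. For $y\in\Gh$, write $\rk y=\rank(y-1)$.

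\begin{lem}\label{l: rank}
Let $y,z\in\Gh$ satisfy $\rk y,\rk z\leq n/8$, let $1\leq t\leq n/8$, and let $x$ be sampled from a $t$-design. With probability at least $1-Q^{-tn/2}$,
\[
\rk(y\cdot xzx^{-1})\geq\rk y+\rk z-2t .
\]
\end{lem}
\begin{proof}
Put $X=xzx^{-1}-1$ and $Y=1-y^{-1}$, so that $\rk(yxzx^{-1})=\rank(X+Y)$. Frobenius's rank inequality gives
\[
\rank(X+Y)\geq\rank X+\rank Y-\dim(\im X\cap\im Y)-\dim(\im X^{T}\cap\im Y^{T}).
\]
If the first intersection has dimension at least $t$, then $xE\subseteq\im Y$ for one of the at most $Q^{tn/8}$ subspaces $E\subseteq\im(z-1)$ of dimension $t$. Fix such an $E$. For uniform $x$, we reveal the images of a basis of $E$ one at a time. By Lemma~\ref{l: orbit}, the event $xE\subseteq\im Y$ has probability at most $(Q^{n/8}/Q^{n-t-2})^t$. For a design its probability is at most twice this. The second intersection is treated in the same way in $V^*$. The total probability of failure is at most $4Q^{-t(5n/8-2)}\leq Q^{-tn/2}$.
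\end{proof}

\begin{prop}\label{p: perturb}
Let $1\leq t\leq n/512$, and let $A,B$ be symmetric $t$-designs. With high probability a random $g$ satisfies
\[
\|AgB\|_{p,pt}^p\leq Q^{-ptn/1024}
\]
for all even $p\geq2$ with $pt\leq n/128$.
\end{prop}
\begin{proof}
Fix $p$ and put $j=pt$. Choose an even integer $\kappa$ with $n/(32p)\leq\kappa\leq n/(16p)$, and note that $\kappa\geq4t$. There is an element $\sigma\in\Gh$ with $\rk\sigma=\kappa$: take a product of $\kappa/2$ commuting transvections on a subspace of dimension $\lfloor n/2\rfloor-1$, totally singular if there is a form, and let it act dually on an opposite subspace.

Let $g_0\in\Gh$ be random, let $\sigma_1,\sigma_2$ be random conjugates of $\sigma$, and put $g=g_0\sigma_1$ and $g'=g_0\sigma_2$. Then $g$ is uniform, and Lemma~\ref{l: decoupling} applies to the pair $(g,g')$. By Lemma~\ref{l: rank}, outside an event of probability $Q^{-tn/2}$, the element $z=g^{-1}g'$ satisfies
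\begin{equation}\label{e: typical}
2\kappa-2t\leq\rk z\leq2\kappa .
\end{equation}

Fix $g,g'$ satisfying \eqref{e: typical}, and take $\pi=\pi_j$. Expanding the $p$-th power gives
\[
\|T_{g,g'}\|_p^p=\E\,\tau_j(w(g))\,\tau_j(w(g')),
\]
where $w$ has the form \eqref{e: word} with $l=p$. The constants $y_0,\dots,y_p$ are independent, and each has law $B$, $A^2$ or $B^2$, which is a $t$-design.

Let $w_i$ be the initial segment of $w$ that ends with the $i$-th occurrence of $g^{\pm1}$. Put $Y_0=1$ and $Y_i=w_i(g)^{-1}w_i(g')$. With $y=y_{i-1}$, we have
\[
Y_i=g\,y^{-1}Y_{i-1}\,y\,z^{-1}g^{-1}\quad(i\text{ odd}),\qquad Y_i=g^{-1}y^{-1}Y_{i-1}\,y\,gz\quad(i\text{ even}).
\]
In both cases $Y_i$ is conjugate to $Y_{i-1}\cdot yz'y^{-1}$, where $z'$ is a fixed element with $\rk z'=\rk z$, and $y$ is independent of all earlier constants. So the rank changes by at most $2\kappa$ at each step, and it never exceeds $2\kappa p\leq n/8$.

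By Lemma~\ref{l: rank} and \eqref{e: typical}, each step increases the rank by at least $2\kappa-4t\geq\kappa$, except with conditional probability at most $Q^{-tn/2}$. The probability that at least $p/4$ steps are exceptional is therefore at most $2^pQ^{-jn/8}$. Otherwise
\[
\rk Y_p\geq\tfrac34p\kappa-\tfrac14p\cdot2\kappa\geq n/128 .
\]
Since $\rk Y_p\leq n/8$, we have $\supp Y_p=\rk Y_p$. As $w(g)^{-1}w(g')$ is conjugate to $Y_p$, it follows that $\supp w(g)+\supp w(g')\geq n/128$. By \eqref{e: tau},
\[
\|T_{g,g'}\|_p^p\leq Q^{2-jn/128}+2^pQ^{-jn/8}\leq Q^{-jn/256}.
\]

Thus $\|T_{g,g'}\|_p\leq Q^{-tn/256}$ when \eqref{e: typical} holds, and $\|T_{g,g'}\|_p\leq1$ always. Lemma~\ref{l: decoupling} gives $\E\|AgB\|_{p,j}\leq\sqrt2\,Q^{-tn/512}$. Hence $\|AgB\|_{p,j}\leq Q^{-tn/1024}$ except with probability $\sqrt2\,Q^{-tn/1024}$. There are fewer than $n$ values of $p$, so the result follows.
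\end{proof}

\section{Large sets}\label{s: large}

Now $G$ is again of arbitrary Lie type. The next lemma does the job of the Gowers trick in \cite{GPS}.

\begin{lem}\label{l: finish}
For each $\eps>0$ there is an integer $K$ as follows. Let $\mathcal R$ be a set of nontrivial irreducible representations, and let an even integer $p_\rho\geq2$ be given for each $\rho\in\mathcal R$. Suppose that the probability measures $a_1,\dots,a_K$ satisfy $a_i^{[p_\rho]}(\Sigma_\eps)\leq d_\rho^{-\eps}$ for all $i$ and all $\rho\in\mathcal R$. Then, with high probability, random $g_1,\dots,g_K$ satisfy
\[
\|\rho(a_1g_1\cdots a_Kg_K)\|\leq d_\rho^{-1/p_\rho}\qquad\text{for all }\rho\in\mathcal R.
\]
\end{lem}
\begin{proof}
Fix $\rho$, and write $d=d_\rho$ and $p=p_\rho$. By \eqref{e: moment} and Proposition~\ref{p: LT},
\[
\|a_i\|_{p,\rho}^p\leq d^{-\eps}+d^{-c_0\eps}\leq d^{-c_0\eps/2}.
\]
For any matrices $X,Y$, Proposition~\ref{p: ALT} (with $p/2$ and $2$ in place of $u$ and $p$) and Schur's lemma give
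\[
\E_g\|X\rho(g)Y\|_p^p\leq\E_g\tr\bigl(|X|^p\rho(g)|Y^*|^p\rho(g)^{-1}\bigr)=\|X\|_p^p\,\|Y\|_p^p .
\]
Take $K=\lceil10/(c_0\eps)\rceil$ and $X=\rho(a_1g_1\cdots a_Kg_K)$. By induction, $\E\|X\|_p^p\leq d^{-5}$. Since $\|X\|^p\leq d\|X\|_p^p$, the probability that $\|X\|^p>d^{-1}$ is at most $d^{-3}$. The sum of these probabilities over $\rho$ is at most $e^{-cL}$, by Proposition~\ref{p: facts}(1) and (4).
\end{proof}

From now on we often combine several factors into one block, and then combine blocks. A random element has the same law as a product of two, so we may always insert a new random element after a block without changing the law of the whole product. We may also discard factors at the end of a product, since each has norm at most $1$.

\begin{prop}\label{p: large}
For each $\eps>0$ there are $K$ and $c>0$ as follows. Let $H\geq L$, let $u$ be even, and suppose that the probability measures $a_1,\dots,a_K$ satisfy $a_i^{[u]}(\Sigma_\eps)\leq e^{-\eps H}$. Then, with high probability, every nontrivial irreducible $\rho$ satisfies
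\[
\|\rho(a_1g_1\cdots a_Kg_K)\|\leq\min\{d_\rho,e^H\}^{-c/u}.
\]
\end{prop}
\begin{proof}
Suppose first that the rank is bounded in terms of $\eps$, or that $G$ is classical and $H\geq n^2\log q/512$. Then $H\geq c\log|G|$, and Lemma~\ref{l: finish} applies to all $\rho$ with $p_\rho=u$. So assume that $G$ is classical, that $n$ is large, and that $H<n^2\log q/512$.

If $H<n\log q$, apply Proposition~\ref{p: first} to consecutive pairs. We obtain blocks that satisfy the hypothesis with parameters $\eps'$, $u'$ and $H'=n\log q$, where $H'/u'\geq H/(4u)$. Every nontrivial $\rho$ has $d_\rho\geq e^{cH'}$, so the conclusion for the new parameters implies the conclusion for the old ones. We may therefore assume that $H\geq n\log q$. Put $t=\lfloor H/(n\log q)\rfloor$, so that $1\leq t\leq n/512$.

Apply Lemma~\ref{l: finish} with $p_\rho=u$ to the representations with $d_\rho\leq Q^{tn}\leq e^{2H}$. It gives blocks $b$, each made of boundedly many $a_i$, with $\|\rho(b)\|\leq d_\rho^{-1/u}$ for all these nontrivial $\rho$. We claim that $b^{[4u]}$ and $(b^*)^{[4u]}$ are $t$-designs.

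Let $\mathcal O$ be a $G$-orbit of $t$-dimensional subspaces of $V$ or $V^*$. Every constituent $\rho$ of $\ell^2(\mathcal O)$ has $d_\rho\leq|\mathcal O|\leq Q^{tn}$, so both measures have norm at most $d_\rho^{-4}$ in $\rho$. The $\rho$-isotypic component of a point mass has squared norm at most $d_\rho^2/|\mathcal O|$. Hence either measure maps one given point of $\mathcal O$ to another with probability at most $|\mathcal O|^{-1}\sum_\rho d_\rho^{-2}\leq2/|\mathcal O|$. This proves the claim.

Take two such blocks $b,b'$, and apply Proposition~\ref{p: perturb} to $A=b^{[4u]}$ and $B=((b')^*)^{[4u]}$. By \eqref{e: ALT}, \eqref{e: moment} and Lemma~\ref{l: convert}, there is an absolute $\eps''>0$ such that, with high probability,
\begin{equation}\label{e: all levels}
(bgb')^{[4up]}(\Sigma_{\eps''})\leq q^{-\eps''ptn}\qquad\text{for all even $p\geq2$ with }pt\leq n/128 .
\end{equation}

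Given any nontrivial irreducible $\rho$, let $p\geq2$ be the least even integer with $ptn\log q\geq\frac1{256}\log d_\rho$. As $d_\rho\leq q^{n^2}$, we have $pt\leq n/256+2t\leq n/128$. So \eqref{e: all levels} applies, and its right side is at most $d_\rho^{-\eps''/256}$. Since $tn\log q\geq H/2$, we also have $p\leq2+\log d_\rho/H$. A last application of Lemma~\ref{l: finish}, to the blocks $bgb'$ with $p_\rho=4up$, bounds the norm by
\[
d_\rho^{-1/(4up)}\leq\min\{d_\rho,e^H\}^{-1/(12u)}.\qedhere
\]
\end{proof}

\section{Small sets}\label{s: small}

It remains to reach the hypothesis $H\geq L$ of Proposition~\ref{p: large}. Put $\eps_1=1/(2C_0)$, so that $|\Sigma_{\eps_1}|\leq|G|^{1/2}$ by Proposition~\ref{p: facts}(3). Say that two sequences $(x_1,\dots,x_k)$ and $(y_1,\dots,y_k)$ in $G$ are \emph{far apart} if
\[
\prod_i|(x_i^{-1}y_i)^G|\geq|G|^{4/c_0}.
\]
Given $g_1,\dots,g_k$, the \emph{value} of the first sequence is $x_1g_1\cdots x_kg_k$.

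\begin{lem}\label{l: far}
Let $x$ and $y$ be the values, at random $g_1,\dots,g_k$, of two sequences that are far apart. Then $x^{-1}y$ takes each value in $G$ with probability at most $2/|G|$.
\end{lem}
\begin{proof}
We have $x^{-1}y=z_k$, where $z_0=1$ and $z_i=(z_{i-1}^{x_i}\cdot x_i^{-1}y_i)^{g_i}$. By induction, $z_k$ is distributed as a product of independent random conjugates of the elements $x_i^{-1}y_i$. By Frobenius's formula and Propositions~\ref{p: LT} and~\ref{p: facts}(4), each value has probability at most
\[
\frac1{|G|}\sum_\chi\chi(1)^2\prod_i\frac{|\chi(x_i^{-1}y_i)|}{\chi(1)}\leq\frac1{|G|}\sum_\chi\chi(1)^{-2}\leq\frac2{|G|}.\qedhere
\]
\end{proof}

\begin{prop}\label{p: small}
There is an absolute constant $\eps_2>0$ as follows. Let $N\geq16$ and $p=2\lceil L/\log N\rceil$. Let $b_1,\dots,b_N$ be the values, at one random tuple, of $N$ sequences that are pairwise far apart. Let $b_1',\dots,b_N'$ arise in the same way from a second family of sequences and an independent tuple, and let $g$ be a further random element. Then $a=\frac1N\sum b_igb_i'$ satisfies
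\[
a^{[p]}(\Sigma_{\eps_2})\leq e^{-\eps_2L}
\]
with high probability.
\end{prop}
\begin{proof}
We have $(4/N)^{p/2}\leq e^{-L/2}$ and $p\leq2L+2$. By Lemma~\ref{l: words} and Markov's inequality, it is enough to show, for some absolute $\eps>0$, that each word $w$ supplied by that lemma satisfies $w(g)\in\Sigma_\eps$ with probability at most $e^{-cL}$.

Write $g=\gamma z\gamma'$, where $\gamma,\gamma'$ are random and $z$ is independent of them. We are free to choose the law of $z$. Then
\[
w(g)=y_0'\,z^{-1}y_1'\,z\,y_2'\cdots z\,y_l',
\]
where the inner constants are $y_1'=\gamma^{-1}y_1\gamma$, $y_2'=\gamma'y_2(\gamma')^{-1}$, and so on. The element $b_i'(b_j')^{-1}$ is conjugate to $(b_j')^{-1}b_i'$. So, by Lemma~\ref{l: far}, the law of each inner $y_i'$ is at most twice the uniform law. There are three cases.

\emph{Case 1: $G$ is classical, $n$ is large, and $\log q\leq\sqrt r$.} Put $\alpha=\eps_1/C_0$. Except with probability $2p|G|^{-1/2}$, all inner constants lie outside $\Sigma_{\eps_1}$, and so have support at least $\alpha n$. Also $l\leq4\sqrt r+2\leq\alpha n/10$. Lemmas~\ref{l: trajectory} and~\ref{l: convert} now give the required bound.

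\emph{Case 2: $G$ is classical, $n$ is large, and $\log q>\sqrt r$.} Write $V=W_+\oplus W_0\oplus W_-$ with $\dim W_\pm=\kappa=2\lfloor n/8\rfloor$. If there is a form, take $W_\pm$ totally singular and in duality, with $W_0=(W_+\oplus W_-)^\perp$. Let $E_+,E_0,E_-$ be the corresponding projections. For random $\xi\in\Fq^*$ put
\[
z=\xi E_++E_0+\xi^{-1}E_- .
\]
This lies in $\Gh$, because $\kappa$ is even.

Take a Borel subgroup stabilizing $W_+$ and $W_+\oplus W_0$. If $y$ lies in its big Bruhat cell, then $E_-yE_+$ has rank $\kappa$. By the order formulae, the big cell has density at least $((q-1)/(q+1))^n\geq1-2n/q$. The same holds with $+$ and $-$ exchanged. So, except with probability $4pn/q$, each of $E_-y_1'E_+$, $E_+y_2'E_-,\dots$ has rank $\kappa$. In that event $w(g)$ is a Laurent polynomial in $\xi$, with exponents in $[-l,l]$, whose leading coefficient
\[
X=y_0'E_-y_1'E_+y_2'E_-\cdots E_+y_l'
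\]
has rank $\kappa$.

Over the algebraic closure, choose a $\kappa$-dimensional subspace $U$ meeting both $\ker X$ and $\im X$ trivially. Choose a linear map $\beta$ to a $\kappa$-dimensional space that vanishes on $U$ and is injective on $\im X$. Then $\det(\beta w(g)|_U)$ is a nonzero Laurent polynomial in $\xi$, with at most $2l\kappa$ nonzero roots. For every other $\xi$ and every scalar $\lambda$, the map $\beta(w(g)-\lambda)|_U=\beta w(g)|_U$ is invertible, so $\supp w(g)\geq\kappa\geq n/5$. By \eqref{e: support}, $w(g)\notin\Sigma_{1/(5C_0)}$. The total probability of failure is $O(pn/q)$. This is at most $q^{-1/2}\leq e^{-L/4}$, since $p=O(\log q)$ and $n=O(\log^2q)$.

\emph{Case 3: the rank is bounded.} By Proposition~\ref{p: facts}(2) we may choose $\eps$ with $\Sigma_\eps=\{1\}$. Let $z$ be uniform. Take a nontrivial irreducible subquotient of the defining module of $\mathbf G$, and let $E_\pm$ be the projections onto its highest and lowest weight lines. Neither of the functions $y\mapsto E_\mp yE_\pm$ is identically zero on $\mathbf G$. By Proposition~\ref{p: SZ}, the product $X$ displayed above therefore has rank one, except with probability $O(pq^{-c})$.

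In that event, choose a linear functional $\varphi$ that vanishes on scalar matrices and has $\varphi(X)\neq0$. Consider $\varphi(w(g))$ as a polynomial in $z\in\mathbf G$, of degree $O(p)$. Along the one-parameter subgroup given by the sum of the positive coroots, its leading coefficient is $\varphi(X)$. So it is not identically zero. It vanishes whenever $w(g)=1$ in $G$, and by Proposition~\ref{p: SZ} this has probability $O(pq^{-c})\leq e^{-cL}$.
\end{proof}

\section{A proof of Theorem~\ref{t: spread}}\label{s: proof}

\begin{proof}[Proof of Theorem~\ref{t: spread}]
The elements $g_1g_2^{-1},\dots,g_{k-1}g_k^{-1},g_k$ are uniform and independent. We may therefore study $\mu_1g_1\cdots\mu_kg_k$ in place of the product of conjugates.

Let $\eps=\min\{\eps_1,\eps_2,1/4\}$, and let $K$ be given by Proposition~\ref{p: large}. The existence of a spread measure forces $M\leq|G|$, so $k\geq C$. Form $2K$ consecutive runs of $k'=\lfloor k/(2K)\rfloor\geq k/(4K)$ factors each, and discard any factors left over. Put
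\[
h=\min\{k'\log m,\log|G|\}.
\]
By taking $C$ large we may assume that $h$ exceeds any given constant, and that $M^{k'/100}\geq|G|^{4/c_0}$.

Sample two independent sequences from the measures of one run. They are far apart as soon as at least $k'/100$ of their coordinates satisfy $|(x_i^{-1}y_i)^G|\geq M$. Since $m\geq4/3$, the probability that they are not far apart is at most
\begin{equation}\label{e: close}
\sum_{i<k'/100}\binom{k'}{i}m^{-(k'-i)}\leq2^{0.081k'}m^{-0.99k'}\leq m^{-k'/2}.
\end{equation}

Suppose first that $h\geq L$. Let $a$ be the product corresponding to one run. By \eqref{e: close} and Lemma~\ref{l: far},
\[
\E\,a^{[2]}(\Sigma_{\eps_1})\leq m^{-k'/2}+2|G|^{-1/2}\leq3e^{-h/2}.
\]
Hence, with high probability, $a^{[2]}(\Sigma_\eps)\leq e^{-h/4}$ for every run. Proposition~\ref{p: large}, with $u=2$ and $H=h$, bounds the norm in $\rho$ by $\min\{d_\rho,m^{k'}\}^{-c}$. This suffices, as $k'\geq k/(4K)$.

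Now suppose that $h<L$, so that $h=k'\log m$. Put $N=\lfloor e^{h/8}\rfloor\geq16$, and sample $N$ independent sequences from each run. Group the runs into $K$ consecutive pairs, and insert a random element $g$ between the two members of each pair. The product corresponding to a pair is the average, over the samples, of $\frac1N\sum b_igb_i'$, where $b_i$ and $b_i'$ are the values of the sampled sequences. The whole product is then an average of products of $K$ such measures.

Call the sample good if the sequences within each run are pairwise far apart. By \eqref{e: close}, it fails to be good with probability at most $2KN^2e^{-h/2}\leq2Ke^{-h/4}$. Fix a good sample. Apply Proposition~\ref{p: small}, and then Proposition~\ref{p: large} with $H=L$ and $u=2\lceil L/\log N\rceil\leq34L/h$. Since $d_\rho\geq e^{cL}$, the sampled product has norm at most $e^{-ch}$ in every nontrivial irreducible $\rho$, except with probability $e^{-cL}$.

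By Markov's inequality, with high probability the good samples for which this bound fails have total weight at most $e^{-cL/2}$. Averaging over the samples, we find that the original product has norm at most
\[
2Ke^{-h/4}+e^{-ch}+e^{-cL/2}
\]
in every nontrivial irreducible $\rho$. As $h<L$ and $h$ is large, this is at most $m^{-c'k}$ for an absolute $c'>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: main}]
A set of size at least $s$ is $(\minclass(G),s)$-spread. By Proposition~\ref{p: facts}(3), it is also $(s^{1/(2C_0)},s^{1/2})$-spread. If $k\geq Cr$, apply Theorem~\ref{t: spread} with the first pair of parameters, using Proposition~\ref{p: facts}(2). If $k\geq C\log|G|/\log s$, apply it with the second pair.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c: few}]
Groups of bounded order are covered by Theorem~\ref{t: lns}. For the others, put $s=|S|$ and take the least $k$ allowed in Theorem~\ref{t: main}. Fix conjugates satisfying its conclusion, and let $\nu$ be the product of their uniform measures. For $t=\lceil(4/c)\max\{1,\log|G|/(k\log s)\}\rceil$ we have $\|\rho(\nu^t)\|\leq d_\rho^{-4}$. Fourier inversion gives
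\[
\bigl||G|\nu^t(x)-1\bigr|\leq\sum_{\rho\neq1}d_\rho^{-2}<1
\]
for every $x\in G$. So the support of $\nu^t$ is $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c: growth}]
Let $\nu$ be the product of the uniform measures on the sets $S_i^{g_i}$, and suppose that the conclusion of Theorem~\ref{t: main} holds, with $c\leq1/2$. Put $D=(|G|/|B|)^{1/5}$. In $\ell^2(G)$, the $\rho$-isotypic component of $1_B$ has squared norm at most $d_\rho^2|B|^2/|G|$. Also $\sum_{d_\rho\leq D}d_\rho^2\leq2D^4$, by Proposition~\ref{p: facts}(4). Hence
\[
\|\nu*1_B\|_{\ell^2}^2\leq|B|\bigl(2D^{-1}+\min\{D,s^k\}^{-2c}\bigr)\leq3|B|\min\{|G|/|B|,s^k\}^{-2c/5}.
\]
The Cauchy--Schwarz inequality gives $|B|^2\leq|AB|\,\|\nu*1_B\|_{\ell^2}^2$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c: classes}]
Put $\mu_i=(2+x_i+x_i^{-1})/4$. Form a sufficiently large constant number of consecutive runs, in each of which the class sizes have product at least $|G|^{8/c_0}$. The exponents of two independent samples of $\mu_i$ differ by exactly one with probability $1/2$. So, by symmetry, two independent sequences sampled from a run are far apart with probability at least $1/2$. By Lemma~\ref{l: far} and Markov's inequality, the product of the $\mu_i$ in each run is almost surely $(|G|^{\eps_1},4/3)$-spread.

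Conjugating a whole run by a further random element does not change its law. Theorem~\ref{t: spread} therefore shows that, almost surely, $\|T_1\cdots T_k\|\leq1-c$ for every nontrivial irreducible $\rho$, where $T_i=\rho(\mu_i)$ and $c>0$ is absolute.

If $0\leq T\leq1$, then convexity in an eigenbasis of $T$ gives, for any vectors $v,v'$,
\[
\|Tv'-v\|^2=\|T(v'-v)-(1-T)v\|^2\leq\|v'-v\|^2+\langle(1-T)v,v\rangle .
\]
Applying this to each $T_i$ in turn, we obtain, for a unit vector $v$,
\[
c^2\leq\|T_1\cdots T_kv-v\|^2\leq\sum_i\langle(1-T_i)v,v\rangle=\tfrac14\sum_i\|\rho(x_i)v-v\|^2.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ara} H.~Araki, \emph{On an inequality of Lieb and Thirring}, Lett. Math. Phys. \textbf{19} (1990), 167--170.

\bibitem{BB} O.~Becker and E.~Breuillard, \emph{Uniform expansion in finite groups of Lie type}, arXiv:2608.00755.

\bibitem{BG} J.~Bourgain and A.~Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\mathbb F_p)$}, Ann. of Math. (2) \textbf{167} (2008), 625--642.

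\bibitem{BGGT} E.~Breuillard, B.~Green, R.~Guralnick and T.~Tao, \emph{Expansion in finite simple groups of Lie type}, J. Eur. Math. Soc. \textbf{17} (2015), 1367--1434.

\bibitem{BS} A.~Broder and E.~Shamir, \emph{On the second eigenvalue of random regular graphs}, Proc. 28th IEEE Symposium on Foundations of Computer Science (1987), 286--294.

\bibitem{EJ} S.~Eberhard and U.~Jezernik, \emph{Babai's conjecture for high-rank classical groups with random generators}, Invent. Math. \textbf{227} (2022), 149--210.

\bibitem{GLPS} N.~Gill, N.~Lifshitz, L.~Pyber and E.~Szab\'o, \emph{Initiating the proof of the Liebeck--Nikolov--Shalev conjecture}, arXiv:2408.07800.

\bibitem{GPSS} N.~Gill, L.~Pyber, I.~Short and E.~Szab\'o, \emph{On the product decomposition conjecture for finite simple groups}, Groups Geom. Dyn. \textbf{7} (2013), 867--882.

\bibitem{GPS} N.~Gill, L.~Pyber and E.~Szab\'o, \emph{A generalization of a theorem of Rodgers and Saxl for simple groups of bounded rank}, Bull. Lond. Math. Soc. \textbf{52} (2020), 464--471.

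\bibitem{KLN} M.~Kassabov, A.~Lubotzky and N.~Nikolov, \emph{Finite simple groups as expanders}, Proc. Natl. Acad. Sci. USA \textbf{103} (2006), 6116--6119.

\bibitem{LaS} V.~Landazuri and G.~M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra \textbf{32} (1974), 418--443.

\bibitem{LT} M.~Larsen and P.~H. Tiep, \emph{Uniform character bounds for finite classical groups}, Ann. of Math. (2) \textbf{200} (2024), 1--70.

\bibitem{LNS} M.~W. Liebeck, N.~Nikolov and A.~Shalev, \emph{Product decompositions in finite simple groups}, Bull. Lond. Math. Soc. \textbf{44} (2012), 469--472.

\bibitem{LP} M.~W. Liebeck and L.~Pyber, \emph{Upper bounds for the number of conjugacy classes of a finite group}, J. Algebra \textbf{198} (1997), 538--562.

\bibitem{LS99} M.~W. Liebeck and A.~Shalev, \emph{Simple groups, permutation groups, and probability}, J. Amer. Math. Soc. \textbf{12} (1999), 497--520.

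\bibitem{LS05} M.~W. Liebeck and A.~Shalev, \emph{Fuchsian groups, finite simple groups and representation varieties}, Invent. Math. \textbf{159} (2005), 317--367.

\bibitem{Lif} N.~Lifshitz, \emph{Completing the proof of the Liebeck--Nikolov--Shalev conjecture}, arXiv:2408.10127.

\bibitem{MP} A.~Mar\'oti and L.~Pyber, \emph{A generalization of the diameter bound of Liebeck and Shalev for finite simple groups}, arXiv:2003.14270.

\bibitem{RS} D.~M. Rodgers and J.~Saxl, \emph{Products of conjugacy classes in the special linear groups}, Comm. Algebra \textbf{31} (2003), 4623--4638.

\bibitem{Tom} G.~M. Tomanov, \emph{Generalized group identities in linear groups}, Mat. Sb. \textbf{123} (1984), 35--49.

\end{thebibliography}

\end{document}
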